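\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\numberwithin{figure}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{Set-coloring Ramsey numbers and the Erd\H{o}s--Szemer\'edi problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The set-coloring Ramsey number $R(n;r,r-1)$ is the least $N$ such that every $r$-coloring of the edges of $K_N$ has $n$ vertices among which some color does not appear. For large $n$, it has been known since the work of Erd\H{o}s and Szemer\'edi in 1972 to lie between $2^{cn/r}$ and $2^{C(n/r)\log r}$. Here we replace the factor $\log r$ by $(\log\log r)^{1+o(1)}$. The main step is to show that a graph with no large, almost complete bipartite subgraph has an independent set about as large as that of a random graph of the same density. This rests on a new result about dense rectangles in sparse matrices of small factorization norm.
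\end{abstract}

\section{Introduction}

At each end of their range, set-coloring Ramsey numbers are known only up to a logarithmic factor in the exponent. At one end, this is the problem of estimating the multicolor Ramsey numbers of large cliques. At the other, it is a problem left open by Erd\H{o}s and Szemer\'edi more than fifty years ago. This paper concerns the second problem, where we reduce the gap exponentially.

To be precise, suppose that each edge of $K_N$ is assigned $s$ out of $r$ available colors. We write $R(n;r,s)$ for the least $N$ which forces $n$ vertices whose edges all carry one and the same color. Conlon, Fox, Pham and Zhao~\cite{CFPZ} showed that these numbers are governed by error-correcting codes when $s/r$ is near $1-\frac{1}{n-1}$, the threshold at which they begin to grow. Beyond the threshold, Conlon, Fox, He, Mubayi, Suk and Verstra\"ete~\cite{CFHMSV} proved that $R(n;r,s)=2^{\Theta(nr)}$ for large $n$ if $s/r$ is bounded away from $0$ and $1$, and Arag\~ao, Collares, Marciano, Martins and Morris~\cite{ACMMM} determined $\log R(n;r,s)$ up to polylogarithmic factors in nearly all other cases.

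When $s=r-1$, we may label each edge by the one color that it lacks. Thus, $R(n;r,r-1)$ is the least $N$ such that every ordinary $r$-coloring of $K_N$ has a set of $n$ vertices which misses a color. This case was raised by Erd\H{o}s, Hajnal and Rado~\cite{EHR} in 1965. A random coloring and a theorem of Erd\H{o}s and Szemer\'edi~\cite{ES} show that, for $n\ge r$,
\begin{equation}\label{eq:ES}
2^{cn/r}\le R(n;r,r-1)\le 2^{C(n/r)\log r}.
\end{equation}
Narrowing this gap is singled out as a major problem in~\cite{CFHMSV}. To our knowledge, the order of neither exponent has been improved (see~\cite{CFW,Liu} for recent accounts). Our main result removes almost all of the logarithm.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all $r\ge C$ and $n\ge3$,
\[
R(n;r,r-1)\le n^{C(\log\log r)^3}\exp\left(C\,\frac nr\,\log\log r\,(\log\log\log r)^3\right).
\]
In particular, if $n\ge r\log^2r$, then $\log R(n;r,r-1)\le\frac nr(\log\log r)^{1+o(1)}$, where $o(1)\to0$ as $r\to\infty$.
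\end{thm}

Since $R(n;r,r-1)\ge\max(n,2^{cn/r})$, this determines $\log R(n;r,r-1)$ to within a factor $O((\log\log r)^3)$ for every $n$. For $N$ large in terms of $r$, it says that every $r$-coloring of $K_N$ has a set of $r\log N/(\log\log r)^{1+o(1)}$ vertices which misses a color, whereas a random coloring has no such set larger than $O(r\log N)$.

Erd\H{o}s and Szemer\'edi consider only the sparsest color. They show that a graph of density $p$ has a clique or an independent set of size $\Omega(\log N/(p\log(1/p)))$. This is sharp, as shown by disjoint unions of almost complete graphs, so a better bound must use the colors together. We show that, in a sense, almost complete pieces are the only reason for the logarithm. Say that two disjoint sets of $t$ vertices form a \emph{$\delta$-dense pair of order $t$} if at most $\delta t^2$ of the pairs between them are non-edges.

\begin{thm}\label{thm:pairs}
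There is an absolute constant $C$ such that the following holds for all $0<\delta\le1/2$ and $p>0$ and all integers $n\ge2$ and $t\ge1$. If a graph has
\[
N\ge t\exp\left(C(pn+\log n)\log^2(1/\delta)\right)
\]
vertices and at most $pN^2/2$ edges, then it has an independent set of size $n$ or a $\delta$-dense pair of order $t$.
\end{thm}

For fixed $\delta$, the random graph shows that the term $pn$ is of the right order. Dense pairs are useful for Theorem~\ref{thm:main} because a pair which is almost complete in one color leaves little room for the others.

To prove Theorem~\ref{thm:pairs}, we build an independent set greedily, using the entropy potential from OpenAI's recent proof~\cite{OAI} of the Ajtai--Erd\H{o}s--Koml\'os--Szemer\'edi conjecture, where it is credited to Davies. In~\cite{OAI}, the cost of a step is controlled by counting triangles. Our graphs may have many triangles, so we instead reweight the surviving vertices after each step. If no reweighting succeeds, we obtain a sparse matrix of small factorization norm which is large on many edges, and we prove that every such matrix has a large dense rectangle.

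We begin, in the next section, with the short deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:pairs}. The result on matrices is proved in Section~\ref{sec:matrix} and Theorem~\ref{thm:pairs} in Section~\ref{sec:graphs}. Logarithms are natural and the constants implicit in $O(\cdot)$ are absolute unless a subscript says otherwise.

\section{From dense pairs to set colorings}\label{sec:deduce}

We will need the theorem of Erd\H{o}s and Szemer\'edi in the following form. We include their argument for completeness.

\begin{lem}[\cite{ES}]\label{lem:ES}
If $0<p\le1/8$, then every graph with $N\ge8np^{-16pn}$ vertices and at most $pN^2/2$ edges has a clique or an independent set of size $n$.
\end{lem}

\begin{proof}
The set $U$ of vertices of degree at most $2pN$ has size at least $N/2$. Let $I$ be a largest independent set in $U$ and suppose that $|I|<n$. At least $N/4-n\ge N/8$ vertices of $U\setminus I$ have at most $k=\lfloor8pn\rfloor$ neighbors in $I$. Since $I$ has at most $p^{-8pn}$ subsets of size at most $k$, at least $p^{-8pn}\ge\binom{n+k-1}{k}$ of these vertices have the same neighborhood in $I$. By the maximality of $I$, no $k+1$ of them are independent, so the Erd\H{o}s--Szekeres bound gives a clique of size $n$.
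\end{proof}

Fix an ordinary $r$-coloring of a complete graph. We write $\mathcal D(\delta,y)$ for the statement that, for every integer $t\ge1$, each set of at least $te^y$ vertices contains a $\delta$-dense pair of order $t$ in some color. We write $\mathcal S(\rho,y)$ for the statement that, for every real $t\ge1$, each set of at least $te^y$ vertices has a subset $T$ with $|T|\ge t$ in which some color has at most $(\rho/r)|T|^2/2$ edges. Note that $\mathcal S(1,0)$ always holds. The next lemma uses the familiar device, found for example in~\cite{EH}, of nesting dense pairs along a binary tree.

\begin{lem}\label{lem:tree}
If $4/r\le\delta\le1/2$ and $y\ge1$, then $\mathcal D(\delta,y)$ implies $\mathcal S(10\delta,10y\log(1/\delta))$.
\end{lem}

\begin{proof}
Fix an integer $t\ge1$ and let $k=2\lceil e^y\rceil$. Call a set $T$ of $2^dt$ vertices \emph{$d$-good} if there are at most $2^d-1$ colors which together cover all but $(2^{-d}+4\delta)|T|^2/2$ of its edges. We claim that every set of at least $tk^d$ vertices has a $d$-good subset. This is trivial for $d=0$.

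For $d\ge1$, take a $\delta$-dense pair $X,Y$ of order $2tk^{d-1}$ in some color $i$. By induction, we can cover at least half of $X$ with disjoint $(d-1)$-good sets, and likewise for $Y$. The products of these sets cover a quarter of $X\times Y$, so some two of them form a $4\delta$-dense pair in color $i$. Their union is $d$-good, since $\frac12(2^{-(d-1)}+4\delta)+2\delta=2^{-d}+4\delta$. This proves the claim.

Now take $d=\lceil\log_2(1/\delta)\rceil$, so that $2^d\le r/2$ and $k^d\le\exp(9y\log(1/\delta))$. In a $d$-good set $T$, at least $r/2$ colors have at most $5\delta|T|^2/2$ edges in total. The lemma follows, as rounding a real $t$ up to an integer costs at most a factor of $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider an $r$-coloring of $K_N$ in which no $n$ vertices miss a color. No color class has an independent set of size $n$, so Theorem~\ref{thm:pairs} shows that
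\[
\mathcal S(\rho,y)\quad\text{implies}\quad\mathcal D\left(\delta,\;y+C(\rho m+\log n)\log^2(1/\delta)\right),
\]
where $m=n/r$. Let $\ell=\log\log r$. Starting from $\mathcal S(1,0)$, we apply this implication and Lemma~\ref{lem:tree} with $\delta=\ell^{-2}$ to get $\mathcal S(10\ell^{-2},y_1)$ with $y_1=O((m+\log n)\log^3\ell)$. Applying both again with $\delta=1/\log r$, we get $\mathcal S(10/\log r,y_2)$ with
\[
y_2=O\left(\ell\left(y_1+m+\ell^2\log n\right)\right)=O\left(m\ell\log^3\ell+\ell^3\log n\right).
\]
Let $p=10/(r\log r)$ and $t=8np^{-16pn}=8ne^{O(m)}$. If $N\ge te^{y_2}$, then Lemma~\ref{lem:ES} gives $n$ vertices which form a clique or an independent set in some color. In either case they miss a color, a contradiction. Hence, $N<te^{y_2}$, which is the first assertion. The second follows because $\ell^3\log n=O(m)$ for $n\ge r\log^2r$.
\end{proof}

\section{Dense rectangles in sparse matrices}\label{sec:matrix}

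In this section, $(X,\mu)$ and $(Y,\nu)$ are finite probability spaces and a \emph{matrix} is a real function on $X\times Y$. All operations on such matrices are entrywise, $\E$ refers to $\mu\times\nu$ and $(f\otimes g)(v,u)=f(v)g(u)$. A \emph{rectangle} is a product of a subset of $X$ and a subset of $Y$. The factorization norm satisfies $\gamma_2(F)\le x$ if there are vectors $a_v,b_u$ in a Euclidean space with $F(v,u)=\langle a_v,b_u\rangle$ and $|a_v|^2,|b_u|^2\le x$. Let
\[
\omega(z)=\min(|z|,z^2).
\]
The following result says that if a constant fraction of the mass of $\omega(F)$ comes from entries which are at least $1$, then there is a large rectangle in which these entries have constant average. Moreover, the rectangle may be chosen so that a prescribed error term $E$ stays under control.

\begin{thm}\label{thm:rect}
For every $K\ge1$, there is $C$ such that the following holds for all $x\ge1$. Let $F,P,E$ be matrices with $\gamma_2(F)\le x$, $0\le P\le F1_{F\ge1}$ and $E\ge0$. If
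\[
\E P\ge e^{-x}\qquad\text{and}\qquad\E[E+\omega(F)]\le K\,\E P,
\]
then there is a rectangle $\mathcal R$ with $\E\left[\left(P-\frac{1+E}{C}\right)1_{\mathcal R}\right]\ge e^{-Cx}$.
\end{thm}

Large rectangles in matrices of small rank or factorization norm have been studied by Lovett~\cite{Lov}, Rothvoss~\cite{Rot}, Sudakov and Tomon~\cite{ST} and Balla, Hambardzumyan and Tomon~\cite{BHT}. Boosting the density from $\E P$ to a constant by random rounding, as in~\cite{Lov,Rot}, costs $x\log(1/\E P)$ in the exponent and gives no control over $E$. Our model is instead the protocol of H\aa stad and Wigderson~\cite{HW} for the disjointness of small sets, in which the two sets are shrunk in turn, so that the costs of the rounds form a geometric series. We shrink the vectors $a_v$ and $b_u$ by passing to a smaller rectangle and changing basis. As in Eldan's stochastic localization~\cite{Eldan}, the available gain is governed by third moments.

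\subsection{Two lemmas}

We say that a matrix has \emph{weight at most $M$} if it is a nonnegative combination of indicator functions of rectangles whose coefficients sum to at most $M$. Weight is submultiplicative, and $f\otimes g$ has weight at most $1$ whenever $f$ and $g$ take values in $[0,1]$.

\begin{lem}\label{lem:weight}
If $\gamma_2(F)\le x$, then $e^{\theta F}$ has weight at most $e^{6|\theta|x}$ for every real $\theta$.
\end{lem}

\begin{proof}
The dual form of Grothendieck's inequality (see~\cite{LS}) says that $F/2x$ is a convex combination of matrices $\sigma\otimes\tau$, where $\sigma$ and $\tau$ take values in $\{-1,1\}$. Each $1\pm\sigma\otimes\tau$ has weight at most $4$, so the same holds for $1\pm F/2x$. Now write $e^{\theta F}=e^{-2|\theta|x}\exp(2|\theta|x(1\pm F/2x))$ and expand the exponential.
\end{proof}

The second lemma shows that the third moment is small when no change of basis helps. In its statement and proof, $\E$ and the norms $\|\cdot\|_k$ refer to the random vectors $a$ and $b$.

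\begin{lem}\label{lem:third}
Let $\kappa>0$ and let $a,b$ be independent random vectors in $\mathbb R^d$ taking finitely many values. Suppose that, for every symmetric $d\times d$ matrix $B$, the variables $\Delta=|e^Ba|^2-|a|^2$ and $\Delta'=|e^{-B}b|^2-|b|^2$, where $e^B$ is the matrix exponential, satisfy
\[
\|e^{-\kappa\Delta}\|_3\le\|e^{\kappa\Delta'}\|_{3/2}\qquad\text{and}\qquad\|e^{-\kappa\Delta'}\|_3\le\|e^{\kappa\Delta}\|_{3/2}.
\]
If $y=\E\langle a,b\rangle^2$, then $|\E\langle a,b\rangle^3|\le18y/\kappa+6y^{3/2}$.
\end{lem}

\begin{proof}
Replace $B$ by $tB$ and let $t\to0$. Up to terms of order $t^3$, we have $\Delta=2t\,a^TBa+2t^2|Ba|^2$, $\Delta'=-2t\,b^TBb+2t^2|Bb|^2$ and $\log\|e^Z\|_k=\E Z+\frac k2\Var Z$ for $Z$ a fixed multiple of $\Delta$ or $\Delta'$. Since $t$ may have either sign, the linear terms give $\E\,a^TBa=\E\,b^TBb$ for all $B$. Thus, $\E\,aa^T$ and $\E\,bb^T$ are the same matrix $\Sigma$. Writing $V_a=\Var(a^TBa)$ and $V_b=\Var(b^TBb)$, the quadratic terms give
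\[
6\kappa^2V_a\le4\kappa\tr(B\Sigma B)+3\kappa^2V_b
\]
and the same inequality with $a$ and $b$ exchanged. Adding the two, we get $V_a,V_b\le3\tr(B\Sigma B)/\kappa$.

Choose coordinates in which $\Sigma$ is diagonal, with entries $\lambda_1\ge\dots\ge\lambda_d$, so that $y=\sum_k\lambda_k^2$. Let $T_{ijk}=\E\,a_ia_ja_k$. Fix $k$ and let $B_{ij}=T_{ijk}$ if $i,j\ge k$ and $B_{ij}=0$ otherwise. In terms of the Frobenius norm, $\tr(B\Sigma B)\le\lambda_k\|B\|^2$, so
\[
\|B\|^2=\operatorname{Cov}(a_k,a^TBa)+\E a_k\cdot\tr(B\Sigma)\le\left(\sqrt{3/\kappa}\,\lambda_k+|\E a_k|\sqrt y\right)\|B\|.
\]
Hence, $\sum_{i,j\ge k}T_{ijk}^2\le6\lambda_k^2/\kappa+2(\E a_k)^2y$. As $T$ is symmetric and $|\E a|^2\le\lambda_1\le\sqrt y$, summing over $k$ gives $\sum_{i,j,k}T_{ijk}^2\le18y/\kappa+6y^{3/2}$. The corresponding tensor $T'$ for $b$ satisfies the same bound. Since $\E\langle a,b\rangle^3=\sum T_{ijk}T'_{ijk}$, the Cauchy--Schwarz inequality completes the proof.
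\end{proof}

\subsection{An extremal rectangle}

We will choose weights on the rows and columns so as to maximize a certain ratio. At the maximum, Lemma~\ref{lem:third} applies. If $F$ were still sparse, its small third moment would then allow us to tilt the weights by $e^{\theta F}$ and increase the ratio. A parameter $\beta$ records the total tilt, so that it can be undone at the end.

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
We may assume that $\mu$ and $\nu$ have full support. Choose $\eps>0$ sufficiently small in terms of $K$ and then $\kappa$ sufficiently large in terms of $\eps$. Let $\Lambda=(2\kappa+4)x$ and $\beta_0=2\log(eK/\eps)$. Note that $|F|\le x$, and fix $d$ such that a factorization witnessing $\gamma_2(F)\le x$ lies in $\mathbb R^d$.

A \emph{state} consists of a number $\beta\ge0$, functions $f\ge0$ on $X$ and $g\ge0$ on $Y$, and vectors $a_v,b_u\in\mathbb R^d$ such that $\langle a_v,b_u\rangle=F(v,u)$ whenever $f(v)g(u)>0$. Writing $W_\beta=(E+\omega(F))e^{-\beta F}+\eps\beta^2F^2$, we associate with a state the quantities
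\begin{align*}
S&=\E[Pe^{-\beta F}f\otimes g],&M_1&=\|f\|_1\|g\|_1,\\
Q&=\E[W_\beta\,f\otimes g],&M_2&=\|fe^{\kappa|a|^2}\|_{3/2}\|ge^{\kappa|b|^2}\|_{3/2}
\end{align*}
and
\[
\Omega=\left(\frac{e^{\beta/2}S}{Q}\right)^{\Lambda}\frac S{M_1}\cdot\frac S{M_2},
\]
with $\Omega=0$ if $S=0$. Note that $\Omega$ is unchanged when $f$ or $g$ is multiplied by a positive constant.

\medskip\noindent\emph{Step 1: Choosing a state.}
Since $0\le P\le F1_{F\ge1}$, we have $S\le Q$, $S\le e^{-\beta}\E[F^2f\otimes g]$ and $S\le e^xM_1\le e^xM_2$. Using the first of these for $\beta\le1$ and the second for $\beta\ge1$, we see that $e^{\beta/2}S/Q\le e^{-\beta/2}/\eps$. The given factorization, with $f=g=1$ and $\beta=0$, has $\Omega\ge\Omega_0=K^{-\Lambda}e^{-(2\kappa+2)x}$. It follows that every state with $\Omega\ge\Omega_0$ satisfies
\begin{equation}\label{eq:apriori}
\frac{e^{\beta/2}S}Q\ge\frac1{eK},\qquad\beta\le\beta_0,\qquad\frac S{M_2}\ge\left(\frac{\eps}{eK}\right)^{\Lambda}.
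\end{equation}

The supremum of $\Omega$ is attained. Indeed, take a maximizing sequence in which both factors of $M_2$ equal $1$. Passing to a subsequence, we may assume that $\beta$, $f$ and $g$ converge and that $a_v$ and $b_u$ converge wherever the limits of $f$ and $g$ are positive. The limit is a state in which $S$, $Q$ and $M_1$ take their limiting values, $S>0$ and $M_2\le1$.

Fix a maximizing state in which both factors of $M_2$ equal $1$. From now on, $\beta,f,g,a,b,S,Q,M_1,M_2$ refer to this state. Our aim in the next three steps is to show that
\[
D:=Q/M_1\ge\eps^2.
\]
Consider any state with parameter $\beta+\theta$, where $\theta\ge0$, and denote its four quantities by $sS$, $qQ$, $m_1M_1$ and $m_2M_2$. By maximality,
\begin{equation}\label{eq:mult}
e^{\Lambda\theta/2}s^{\Lambda+2}\le q^\Lambda m_1m_2.
\end{equation}
Since $\Lambda\ge2$, the AM--GM inequality then gives
\begin{equation}\label{eq:lin}
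(\Lambda+2)e^{\theta/4}s\le\Lambda q+m_1+m_2.
\end{equation}

\medskip\noindent\emph{Step 2: Comparing measures.}
Let $\mu_S$ and $\mu_Q$ be the probability measures on $X$ which record the share of each row in $S$ and in $Q$. Let $\mu_1$ and $\mu_2$ be the probability measures proportional to $f\mu$ and $(fe^{\kappa|a|^2})^{3/2}\mu$, and let $h=\mu_2/\mu_1$ on the support of $f$. Define $\nu_S,\nu_Q,\nu_1,\nu_2$ and $h'$ on $Y$ in the same way. Everything we prove for rows also holds for columns. Differentiating $\log\Omega$ with respect to $\log f(v)$ gives
\begin{equation}\label{eq:stationary}
(\Lambda+2)\mu_S=\Lambda\mu_Q+\mu_1+\mu_2.
\end{equation}

Let $X'$ be a nonempty subset of the support of $f$ and write $s,q,\alpha_1,\alpha_2$ for its measures under $\mu_S,\mu_Q,\mu_1,\mu_2$. Then $s>0$ and, hence, $q>0$. Applying~\eqref{eq:mult} with $f1_{X'}$ in place of $f$ gives $s^{\Lambda+2}\le q^\Lambda\alpha_1\alpha_2^{2/3}$. On the other hand, \eqref{eq:stationary} implies both $s^{\Lambda+2}\ge e^{-3}q^{\Lambda+2}$ and, by AM--GM, $s^{\Lambda+2}\ge q^\Lambda(\alpha_1+\alpha_2)^2/4$. Therefore,
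\[
q^2+\alpha_1^2+\alpha_2^2=O(\alpha_1\alpha_2^{2/3}).
\]
Let $T\ge1$. For $X'=\{h\ge T\}$, we have $\alpha_1\le\alpha_2/T$, so $\alpha_2=O(T^{-3})$ and then $q=O(T^{-3})$. For $X'=\{h<1/T\}$, we have $\alpha_2\le\alpha_1/T$, so $\alpha_1$, $\alpha_2$ and $q$ are all $O(T^{-2})$, and then so is $s$. We conclude that
\begin{equation}\label{eq:tails}
\int h^2\,d\mu_Q=O(1)\qquad\text{and}\qquad\mu_S(h<1/T)=O(T^{-2}).
\end{equation}
Write $\E_2$ for expectation under $\mu_2\times\nu_2$. Then $\E_2W_\beta/D$ is the expectation of $h\otimes h'$ under the probability measure proportional to $W_\beta\,(f\mu\otimes g\nu)$, whose marginals are $\mu_Q$ and $\nu_Q$. By Cauchy--Schwarz and~\eqref{eq:tails},
\begin{equation}\label{eq:W}
\E_2W_\beta=O(D).
\end{equation}

\medskip\noindent\emph{Step 3: Changing basis.}
Given a symmetric matrix $B$, define $\Delta$ and $\Delta'$ as in Lemma~\ref{lem:third}. Replace $a$ by $e^Ba$, $b$ by $e^{-B}b$ and $f$ by $fe^{-3\kappa\Delta}$, keeping $g$ and $\beta$ fixed. By~\eqref{eq:stationary}, the new state has $(\Lambda+2)s-\Lambda q-m_1=\int e^{-3\kappa\Delta}d\mu_2$, so~\eqref{eq:lin} becomes
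\[
\int e^{-3\kappa\Delta}d\mu_2\le\left(\int e^{-3\kappa\Delta}d\mu_2\right)^{2/3}\left(\int e^{3\kappa\Delta'/2}d\nu_2\right)^{2/3}.
\]
This is the first hypothesis of Lemma~\ref{lem:third} for $\mu_2\times\nu_2$, and the second follows by symmetry. Hence, if $y=\E_2F^2$, then $\E_2F^3\le18y/\kappa+6y^{3/2}$.

Let $\Gamma=\omega(F)+\beta F^2+\beta^2|F|^3$. We claim that, entrywise,
\begin{equation}\label{eq:Gamma}
\Gamma\le3\beta^2F^3+9(1+\beta)\omega(F)e^{-\beta F}.
\end{equation}
If $\beta F\ge1$, then each term of $\Gamma$ is at most $\beta^2F^3$. Otherwise, put $z=\beta|F|$ and note that $\beta F^2\le(\beta+z)\omega(F)$. If $F\ge0$, then $z<1$ and $\Gamma\le3(1+\beta)\omega(F)$, while if $F<0$, then $\Gamma+3\beta^2|F|^3\le(1+\beta)(2+5z+4z^2)\omega(F)$. In both cases, \eqref{eq:Gamma} follows.

Suppose now, for a contradiction, that $D<\eps^2$. By~\eqref{eq:W}, $\eps\beta^2y=O(D)$, so $\beta\sqrt y=O(\sqrt\eps)$. Since $\beta y\le\E_2\Gamma$ and $\beta\le\beta_0$, our choice of $\eps$ and $\kappa$ gives
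\[
3\beta^2\E_2F^3\le\left(54\beta/\kappa+18\beta\sqrt y\right)\beta y\le\tfrac12\E_2\Gamma.
\]
Taking expectations in~\eqref{eq:Gamma} and using~\eqref{eq:W} again, we get
\begin{equation}\label{eq:Gamma2}
\E_2\Gamma=O(\beta_0D).
\end{equation}

\medskip\noindent\emph{Step 4: Tilting.}
Let $f_0=f1_{h\ge1/T}$ and $g_0=g1_{h'\ge1/T}$, and let $s_0,q_0$ be the values of $s,q$ when $f,g$ are replaced by $f_0,g_0$. By~\eqref{eq:tails}, we may take $T$ to be an absolute constant such that $s_0\ge1/2$. With $\beta$ fixed, the expression $(\Lambda+2)s-\Lambda q$ is bilinear in the two functions. It is nonnegative at $(f_0,g)$, by~\eqref{eq:stationary}, and at most $2$ at $(f_0,g-g_0)$, by~\eqref{eq:lin}. Therefore,
\begin{equation}\label{eq:restrict}
(\Lambda+2)s_0-\Lambda q_0\ge-2.
\end{equation}

Let $\theta=1/x$. By Lemma~\ref{lem:weight}, $e^{\theta F}=\sum_ic_i1_{X_i\times Y_i}$ with $c_i\ge0$ and $\sum_ic_i\le e^6$. For each $i$, apply~\eqref{eq:lin} to the state with functions $f_01_{X_i}$ and $g_01_{Y_i}$ and parameter $\beta+\theta$, which has $m_1,m_2\le1$. Multiplying by $c_i$ and summing gives
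\[
(\Lambda+2)e^{\theta/4}s_0\le\frac\Lambda Q\,\E[W_{\beta+\theta}\,e^{\theta F}f_0\otimes g_0]+2e^6.
\]
Since $\theta|F|\le1$ and $\theta F^2\le\omega(F)$, we have
\[
W_{\beta+\theta}\,e^{\theta F}-W_\beta=\eps F^2\left((\beta+\theta)^2e^{\theta F}-\beta^2\right)=O(\eps\theta\Gamma).
\]
Moreover, $\E[\Gamma f_0\otimes g_0]\le T^2M_1\E_2\Gamma=O(\beta_0Q)$, by~\eqref{eq:Gamma2}. Thus,
\[
(\Lambda+2)e^{\theta/4}s_0\le\Lambda q_0+O(\eps\beta_0\Lambda\theta)+O(1).
\]
Together with~\eqref{eq:restrict} and $s_0\ge1/2$, this gives $\Lambda\theta/8\le O(\eps\beta_0\Lambda\theta)+O(1)$. But $\eps\beta_0$ is small and $\Lambda\theta=2\kappa+4$ is large, so this is impossible. Hence, $D\ge\eps^2$.

\medskip\noindent\emph{Step 5: Undoing the tilt.}
Since $e^{-\beta F}\le e^\beta+\omega(F)e^{-\beta F}$, the bound on $D$ and~\eqref{eq:apriori} give
\[
\E[(1+E)e^{-\beta F}f\otimes g]\le e^\beta M_1+Q=O_K(S).
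\]
Thus, for a suitable $C_1=C_1(K)$, the matrix $H=P-(1+E)/C_1$ satisfies $\E[He^{-\beta F}f\otimes g]\ge S/2\ge e^{-O_K(x)}$. Applying Lemma~\ref{lem:weight} to $e^{-\beta F}$, we find $0\le f'\le f$ and $0\le g'\le g$ with $\E[Hf'\otimes g']\ge\zeta$, where $\zeta=e^{-O_K(x)}$. Now $H\le x$ and $\|f'\|_{3/2},\|g'\|_{3/2}\le1$, so the entries where $f'$ or $g'$ exceeds $L=(4x/\zeta)^2$ contribute at most $2xL^{-1/2}=\zeta/2$. What remains of $f'\otimes g'$ has weight at most $L^2$, so some rectangle $\mathcal R$ has $\E[H1_{\mathcal R}]\ge\zeta/2L^2=e^{-O_K(x)}$, as required.
\end{proof}

\section{Graphs without dense pairs}\label{sec:graphs}

In this section, we prove Theorem~\ref{thm:pairs}. Let $G$ be a graph on a set $V$ of $N$ vertices and write $N[v]$ for the closed neighborhood of $v$. Let $A(v,u)=1$ if $u\in N[v]$ and $A(v,u)=0$ otherwise.

\subsection{A potential for independent sets}

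Fix $x\ge1$ and let $\lambda=e^x/N$. Following~\cite{OAI}, we define, for each $S\subseteq V$,
\[
\Phi(S)=\max_w\left(\sum_{v\in S}w_v\left(1+\log\frac\lambda{w_v}\right)-\frac12\sum_{u,v\in S}A(v,u)w_vw_u\right),
\]
where the maximum is over all nonnegative weights $w$ on $S$ and vertices of weight zero contribute nothing. Theorem~\ref{thm:pairs} will follow from the next result, which says that, in the absence of dense pairs, some closed neighborhood is cheap to delete.

\begin{thm}\label{thm:step}
There is an absolute constant $C$ such that the following holds whenever $0<\delta\le1/2$ and $L\ge C\log(1/\delta)$. Suppose that, for all $X,Y\subseteq V$,
\begin{equation}\label{eq:nopair}
\sum_{v\in X,\,u\in Y}\bigl(A(v,u)-1+\delta\bigr)\le e^{-CLx}N^2.
\end{equation}
Then every $S\subseteq V$ with $\Phi(S)\ge4x$ contains a vertex $v$ with $\Phi(S\setminus N[v])\ge\Phi(S)-150Lx$.
\end{thm}

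Fix $S$ and weights $w$ attaining $\Phi(S)$. Until the end of the proof of Theorem~\ref{thm:step}, all functions and neighborhoods are restricted to $S$. We write
\[
\int\phi=\sum_{u\in S}w_u\phi(u),\qquad\langle\phi,\psi\rangle=\int\phi\psi,\qquad(A\phi)(u)=\int_{N[u]}\phi,\qquad d=A1.
\]
We also write $z_+=\max(z,0)$ and $\eta(z)=z\log z-z+1$, noting that $\eta$ is convex and $0\le\eta(1+z)\le z^2$ for $z\ge-1$.

The derivative of $z\log(1/z)$ is infinite at $0$, so $w$ is positive on $S$. Differentiating then gives $w_v=\lambda e^{-d(v)}$ and $\Phi(S)=\int(1+d/2)$. Using the formula for $w_v$, we see that if $\phi\ge-1$, then replacing $w$ by $(1+\phi)w$ lowers the expression defining $\Phi(S)$ by exactly
\begin{equation}\label{eq:J}
J(\phi):=\int\eta(1+\phi)+\frac12\langle\phi,A\phi\rangle\ge0.
\end{equation}
Finally, if $U=\{v\in S:d(v)\le3x\}$, then
\begin{equation}\label{eq:high}
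\int_{S\setminus U}d\le N\lambda\cdot3xe^{-3x}\le1.
\end{equation}

Our first lemma extracts two functions from any vertex whose neighborhood is expensive to delete. The first, $g_v$, is large on $N[v]$ and has an exponential upper tail elsewhere. The second, $F_v$, approximates $g_v/L$ and will form a row of a matrix with small factorization norm.

\begin{lem}\label{lem:witness}
Let $L\ge6$ and suppose that $v\in U$ satisfies $\Phi(S)-\Phi(S\setminus N[v])\ge150Lx$. Then there are functions $f_v\ge0$ and $\xi_v$ such that, with $g_v=A(1-f_v)/24$ and $F_v=A\xi_v$,
\begin{enumerate}
\item[(i)] $\int\eta(f_v)\le18Lx$ and $\int_{S\setminus N[v]}(e^{g_v}-2)_+=O(Lx)$;
\item[(ii)] $\int\xi_v^2\le x$ and $\int\omega(F_v)=O(x)$;
\item[(iii)] $\int_{N[v]}\min(F_v,g_v/L)_+\ge9x$.
\end{enumerate}
\end{lem}

\begin{proof}
Among all $f\ge0$ which vanish on $N[v]$, choose one that minimizes $24\int\eta(f)+\frac12\langle H,AH\rangle$, where $H=1-f$. A minimizer exists because, by~\eqref{eq:J}, this expression is at least $23\int\eta(f)$. If $g=AH/24$, then differentiating shows that $f=e^g$ outside $N[v]$. Let
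\[
I=\int_{N[v]}g_+,\qquad I'=\int_{N[v]}(-g)_+,\qquad\Psi=\int_{S\setminus N[v]}g(e^g-1),
\]
all of which are nonnegative. Then $\langle H,AH\rangle=24(I-I'-\Psi)$ and, since $\eta(e^z)\le z(e^z-1)$, we have $\int\eta(f)\le3x+\Psi$. The weights $fw$ vanish on $N[v]$, so
\[
150Lx\le J(-H)\le3x+12I-12I'-11\Psi.
\]
It follows that
\[
T:=\frac I{12x}\ge L,\qquad I'+\Psi\le\frac{12}{11}I,\qquad\int\eta(f)\le\frac32I,\qquad\langle H,AH\rangle\le24I.
\]
Let $f_v=1-(L/T)H$, a convex combination of $1$ and $f$, so that $g_v=(L/T)g$. Then $\int\eta(f_v)\le(L/T)\int\eta(f)\le18Lx$ and $(e^{g_v}-2)_+\le(L/T)g(e^g-1)$, which proves (i).

For a function $\xi$ with $|\xi|\le1/2$, let $\mathcal E(\xi)=2\int\xi^2+\frac12\langle\xi,A\xi\rangle$. By~\eqref{eq:J}, $\mathcal E(\xi)\ge\int\xi^2$. By convexity, $\eta(1+\xi-H/24)\le\eta(f)/24+2\xi^2$. Hence, the inequality $J(\xi-H/24)\ge0$ gives
\[
\langle g,\xi\rangle-\mathcal E(\xi)\le\frac1{24}\int\eta(f)+\frac{\langle H,AH\rangle}{2\cdot24^2}\le\frac I{12}.
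\]
Choose $\xi$ to maximize the left-hand side subject to $|\xi|\le1/2$ and let $g'=g-A\xi-4\xi$. By maximality, $g'$ vanishes where $|\xi|<1/2$ and $g'\xi\ge0$ elsewhere, so $\langle g',\xi\rangle=\frac12\int|g'|$. The left-hand side is therefore equal to $\frac12\int|g'|+\mathcal E(\xi)$, and so
\[
\int|g'|\le I/6\qquad\text{and}\qquad\int\xi^2\le I/12.
\]

Let $\xi_v=\xi/T$, so that $\int\xi_v^2\le x/T\le x$ and $F_v=(g-4\xi-g')/T$. Since $\omega(z)\le2z(e^z-1)$, we have $\int\omega(g)\le I+I'+2\Psi=O(I)$. As $\omega(z/T)\le\omega(z)/T$ and $\omega(z_1+z_2+z_3)\le9\sum_i\omega(z_i)$, it follows that $\int\omega(F_v)=O(I/T)=O(x)$, proving (ii). Finally, since $g_v/L=g/T$,
\[
\int_{N[v]}\min(F_v,g_v/L)_+\ge\frac1T\int_{N[v]}\left(g_+-|g'|-4|\xi|\right)\ge12x-2x-\frac{6x}T\ge9x,
\]
which is (iii).
\end{proof}

\subsection{From expensive vertices to dense pairs}

Theorem~\ref{thm:rect} will give a rectangle in which the edges have constant weight. To make it almost complete, we multiply by $e^{g_v(u)}$. The next lemma shows that this can be done with few rectangles.

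\begin{lem}\label{lem:poisson}
Let $L\ge1$. Suppose that, for each $v\in U$, the function $f_v\ge0$ satisfies $\int\eta(f_v)\le18Lx$, and let $g_v=A(1-f_v)/24$. Then there is a matrix $Z$ on $U\times U$ of weight at most $e^{5Lx}$ such that $Z(v,u)\le e^{g_v(u)}$ for all $v,u$ and $Z(v,u)\ge e^{g_v(u)}/2$ whenever $g_v(u)\ge0$.
\end{lem}

\begin{proof}
For $z\in S$, let $\Pi_z$ be independent Poisson variables with means $w_z/24$. Define
\[
\phi_v=\prod_{z\in S}f_v(z)^{\Pi_z}e^{(1-f_v(z))w_z/24}\qquad\text{and}\qquad\psi_u=e^{d(u)/24}\,1[\Pi_z=0\text{ for all }z\in N[u]],
\]
where $0^0=1$. Taking expectations over $\Pi$, we have $\E\psi_u=1$ and $\E\phi_v\psi_u=e^{g_v(u)}$. Let
\[
Z(v,u)=\E\left[\phi_v\,1[\phi_v\le e^{4Lx}]\,\psi_u\right].
\]
This matrix has weight at most $e^{4Lx+x/8}$ and satisfies the upper bound.

Now suppose that $g_v(u)\ge0$ and let $\E'$ denote expectation under the law with density $\phi_v\psi_ue^{-g_v(u)}$. Under this law, $\Pi_z$ is Poisson with mean $f_v(z)(1-A(u,z))w_z/24$, so
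\[
\E'\log\phi_v=\frac1{24}\left(\int\eta(f_v)-\int_{N[u]}f_v\log f_v\right)\le\frac{18Lx+3x}{24}\le Lx.
\]
Moreover, $\E'[1/\phi_v]\le e^{-g_v(u)}\E\psi_u\le1$. Since $(\log\phi_v)_+\le\log\phi_v+1/\phi_v$, we get $\E'(\log\phi_v)_+\le2Lx$. By Markov's inequality, $\phi_v\le e^{4Lx}$ with probability at least $1/2$ under this law, which is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $w(U)=\int_U1$. By~\eqref{eq:high}, $4x\le\Phi(S)\le(1+3x/2)w(U)+1$, so $w(U)\ge1$. Also, $w(U)\le\lambda N=e^x$. Give $U$ the probability measure $\mu=w/w(U)$, noting that $\mu(v)\le\lambda$ for all $v$.

Suppose that the conclusion fails, so that Lemma~\ref{lem:witness} applies to every $v\in U$. We define three matrices on $U\times U$. Let $F(v,u)=F_v(u)$. Let $P(v,u)=\min(F_v(u),g_v(u)/L)$ if $u\in N[v]$ and this minimum is at least $1$, and let $P(v,u)=0$ otherwise. Let $E(v,u)=(e^{g_v(u)}-2)_+/L$ if $u\notin N[v]$, and let $E(v,u)=0$ otherwise.

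Since $F(v,u)=\langle\xi_v,1_{N[u]}\rangle$, part (ii) of the lemma gives $\gamma_2(F)\le3x$. Since $g_v\le d$, part (iii) and~\eqref{eq:high} give
\[
\int_UP(v,\cdot)\ge9x-d(v)-1\ge5x
\]
for every $v\in U$. In particular, $\E P\ge e^{-x}$. By parts (i) and (ii), each row of $E+\omega(F)$ has integral $O(x)$, so $\E[E+\omega(F)]=O(\E P)$. Theorem~\ref{thm:rect}, applied with $3x$ in place of $x$, now gives an absolute constant $C_0$ and a rectangle $\mathcal R$ with
\[
\E\left[\left(P-\frac{1+E}{C_0}\right)1_{\mathcal R}\right]\ge e^{-3C_0x}.
\]

Let $Z$ be the matrix from Lemma~\ref{lem:poisson}. If $P(v,u)>0$, then $u\in N[v]$ and $Z(v,u)\ge e^{LP(v,u)}/2\ge e^LP(v,u)/2$. If $u\notin N[v]$, then $Z(v,u)\le L(1+E(v,u))$. For $C$ large enough, we have $\delta e^L\ge2C_0L$ and, therefore,
\[
(A-1+\delta)Z\ge\frac{\delta e^L}2P-L(1+E)\ge C_0L\left(P-\frac{1+E}{C_0}\right).
\]
Hence, $\E[(A-1+\delta)Z1_{\mathcal R}]\ge e^{-3C_0x}$. But $Z1_{\mathcal R}\,(\mu\otimes\mu)$ has weight at most $e^{5Lx}\lambda^2$, so~\eqref{eq:nopair} bounds the same expectation above by $e^{5Lx+2x-CLx}$. For $C$ large enough, this is a contradiction.
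\end{proof}

It remains to choose the parameters and iterate.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Raising $p$ to $1/n$ changes $pn+\log n$ by at most a constant factor, so we may assume that $p\ge1/n$. Let $C_1$ be the constant from Theorem~\ref{thm:step}. Put $L=C_1\log(2/\delta)$ and $x=C_2L(pn+\log n)$, where $C_2$ is a sufficiently large absolute constant. If the constant in Theorem~\ref{thm:pairs} is large enough, then $N\ge2te^{C_1Lx}\ge n$.

Suppose first that~\eqref{eq:nopair}, with $\delta/2$ in place of $\delta$ and $C=C_1$, fails for some $X$ and $Y$. Then $|X|,|Y|\ge e^{-C_1Lx}N\ge2t$ and $A$ vanishes on at most $\delta|X||Y|/2$ entries of $X\times Y$. Pick a random $t$-element subset $X'$ of $X$ and then a random $t$-element subset $Y'$ of $Y\setminus X'$. Each entry of $X\times Y$ lies in $X'\times Y'$ with probability at most $2t^2/(|X||Y|)$, so some outcome is a $\delta$-dense pair of order $t$.

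We may therefore assume that Theorem~\ref{thm:step} applies. The entries of $A$ sum to at most $pN^2+N\le2pN^2$. Give all vertices equal weight, with total weight $m=x/4p$. Since $\log m\le\log(xn)\le x/4$, we get
\[
\Phi(V)\ge m(x-\log m-pm)\ge\frac{x^2}{8p}\ge150Lxn+4x.
\]
Starting from $S=V$, we can thus apply Theorem~\ref{thm:step} $n$ times, each time choosing a vertex and deleting its closed neighborhood. The chosen vertices form an independent set of size $n$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} does not quite close the gap in~\eqref{eq:ES}, though it suggests that the random coloring gives the truth, that is, that $R(n;r,r-1)=2^{\Theta(n/r)}$ for $n$ large. The remaining factor of $\log\log r$ is the depth of the tree in Lemma~\ref{lem:tree}, which we need in order to turn dense pairs into a single dense set. It is natural to ask whether Theorem~\ref{thm:pairs} remains true with a set of $t$ vertices of density at least $1-\delta$ in place of the dense pair. If so, the tree could be skipped.

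Our argument also uses the fact that each edge lacks only one color, so that a single dense color excludes all the others. For general $s\ge r/2$ and large $n$, the upper bound of~\cite{CFHMSV} is
\[
\log R(n;r,s)=O\left(\frac{n(r-s)^2}r\log\frac r{r-s}\right),
\]
and the lower bound of~\cite{ACMMM} matches it in most of the range, apart from the logarithm. Can the logarithm be replaced by a power of $\log\log\frac r{r-s}$ here too? One would need a pair which is dense for about $r-s$ missing colors at once, and we do not know how to find one efficiently.

\end{document}
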